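\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
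\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\rs}{^{\mathrm{rs}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\St}{St}

\begin{document}
\title[Cotangent bundles of flag varieties]{Cohomology vanishing on cotangent bundles of flag varieties in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a dominant line bundle on the cotangent bundle of a flag variety $G/P$ has no higher cohomology, for every semisimple group $G$, every parabolic subgroup $P$, and every characteristic. The same holds on the bundle of nilradicals, which can differ from the cotangent bundle in characteristics $2$ and $3$. We also show that both varieties carry tilting bundles.
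\end{abstract}

\maketitle

\section{Introduction}

Over $\mathbb C$, a dominant line bundle on a flag variety $G/P$ acquires no higher cohomology when it is pulled back to the cotangent bundle \cite{Hes76,Bro93,Bro94}. This is a basic tool in the study of nilpotent orbits. It computes the graded character of the ring of functions on $T^*(G/P)$, and shows that this ring has rational singularities. Much less is known in characteristic $p$, where the Grauert--Riemenschneider theorem is not available. There are even two statements to prove, because $(\fg/\fp)^*$ need not be isomorphic to the Lie algebra $\fu_P$ of the unipotent radical of $P$.

After work of Andersen and Jantzen \cite{AJ84}, the vanishing was proved by Kumar, Lauritzen and Thomsen \cite{KLT99} when $p$ is good and either $P$ is a Borel subgroup or the line bundle is ample on $G/P$. For arbitrary $P$ in type $\mathsf A$, it is due to Mehta and van der Kallen \cite{MvdK92} for the trivial line bundle, and to Tange \cite{Tan24} in general. Thomsen \cite{Tho00} treats some further parabolic subgroups. These results leave two problems; see \cite[Chapter 5]{BK05}. One is the case of bad characteristic, even for Borel subgroups. The other is the case of a general parabolic subgroup, even for the trivial line bundle in good characteristic, where the vanishing appears as a hypothesis in \cite{BMR06,BNPP14}. As far as we know, both have remained open. Theorem \ref{thm:main} settles both.

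Like Spice and Tsai \cite{ST26}, who build on \cite{KW76}, we treat $\fg$ and $\fg^*$ side by side without identifying them, and we use two of their devices, in Sections \ref{sec:refl} and \ref{sec:exotic} respectively. The first is that regular semisimple elements are dense in $\fg^*$ (respectively, $\fg$) as soon as no coroot (respectively, root) has zero differential, whether or not $p$ is good. The second is to split $\fg$ along a special isogeny, thereby recovering a self-duality that $\fg$ itself lacks.

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected semisimple group over an algebraically closed field $k$ of characteristic $p>0$, and $P$ a smooth parabolic subgroup. Let $\fn$ be either $(\fg/\fp)^*$ or $\fu_P$, and put $X=G\times^P\fn$.
\begin{enumerate}[label=(\roman*)]
\item\label{van} For every dominant character $\lambda$ of $P$ and every $i>0$,
\[
H^i(X,\cO(\lambda))=R^i\ind_P^G(\Sym\fn^*\otimes k_\lambda)=0.
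\]
\item\label{rat} The ring $k[X]$ is Gorenstein, its graded character is the same as in characteristic $0$, and $X\to\Spec k[X]$ is a rational resolution.
\item\label{tilt} There is a $G$-equivariant tilting bundle on $X$, i.e., a vector bundle without higher self-extensions that generates the derived category of $X$.
\item\label{good} If $p$ is good, then each graded piece of $H^0(X,\cO(\lambda))$ has a good filtration, for every dominant character $\lambda$ of $P$.
\end{enumerate}
\end{theorem}

Part \ref{van} for an arbitrary connected reductive group follows by passing to the simply connected cover of its derived group. It also holds over $\Z$; see Remark \ref{rem:Z}. In large characteristic, part \ref{tilt} is due to Bezrukavnikov and Mirkovi\'c \cite{BM13}.

One would like to allow weights that are not characters of $P$. In characteristic $0$, this is a conjecture of Broer (see \cite{SW00}). We record it in our setting, but prove no cases of it other than those contained in Theorem \ref{thm:main}.

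\begin{conjecture}
If $B\subset P$ is a Borel subgroup, then $H^i(G\times^B\fn,\cO(\lambda))$ vanishes for every dominant character $\lambda$ of $B$ and every $i>0$.
\end{conjecture}

The paper is organised as follows. Section \ref{sec:prep} fixes notation and chooses the isogeny type in which regular semisimple elements are dense. Section \ref{sec:exotic} uses the special isogeny to reduce both cases of the theorem, for $P=B$, to a single bundle. Section \ref{sec:borel} proves the vanishing for that bundle. We use no Frobenius splitting. Instead we show, with differential operators, that non-zero higher cohomology would have to grow faster than the dimension of its support allows. Sections \ref{sec:refl}--\ref{sec:par} produce many complexes on $X$ without higher self-extensions. The techniques there are those of the theory of exotic sheaves \cite{Bez06,BR12,BM13,MR16,AR18,ACR18}; we give proofs because we need them for both $\fg$ and $\fg^*$ and for all $p$. In Section \ref{sec:end} we observe that one of these complexes has rank prime to $p$, and deduce Theorem \ref{thm:main}.

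\section{Notation and preparation}\label{sec:prep}

We keep the notation of Theorem \ref{thm:main}. Fix a maximal torus and a Borel subgroup $T\subset B\subset P$, and let $U$ be the unipotent radical of $B$. Lie algebras are denoted by Fraktur letters. Write $\Lambda$ for the character lattice of $T$, $\Phi$ for the root system, and $W$ for the Weyl group, and fix a $W$-invariant Euclidean norm on $\Lambda\otimes\mathbb R$. The roots of $B$ are the \emph{negative} roots. Let $S$ be the set of simple reflections, and $\rho$ the half-sum of the positive roots. For $I\subset S$ we have the usual objects $\Phi_I$, $W_I$ and $P_I$. Put $\cB=G/B$ and $N=\dim\cB$.

A $P_I$-module $M$ gives a vector bundle $\cL(M)$ on $G/P_I$, and we put $\cO(\lambda)=\cL(k_\lambda)$. The same symbols denote pull-backs to varieties over $G/P_I$.

Put
\[
V=\fg^*\ \text{ if }\fn=(\fg/\fp)^*,\qquad V=\Lie(G_{\mathrm{ad}})\ \text{ if }\fn=\fu_P.
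\]
The non-zero weights of $V$ are the roots, each with multiplicity one. Let $V_I$ be the $P_I$-submodule spanned by the weight spaces for $\Phi^-\cup\Phi_I\cup\{0\}$. If $P=P_I$, then $\fn$ is identified with the sum of the weight spaces for $\Phi^-\setminus\Phi_I$. Put
\[
Y=G\times^BV_\emptyset\subset\cB\times V.
\]

For $\beta\in\Phi$, let $a_\beta$ be the linear form on $V^T$ given by evaluation at $h_\beta=d\beta^\vee(1)$ in the first case, and by $d\beta$ in the second. \emph{It is non-zero}, because $\beta^\vee$ is part of a basis of the cocharacter lattice of $T$, and $\beta$ is part of a basis of the character lattice of $T_{\mathrm{ad}}$. For suitable weight vectors $v_\beta\in V$ and parametrisations $u_\beta$ of the root groups, we have
\begin{equation}\label{eq:root}
u_\beta(x)v=v\pm xa_\beta(v)v_\beta\quad(v\in V^T),\qquad
u_\beta(x)v_{-\beta}\in v_{-\beta}+V^T\pm x^2v_\beta .
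\end{equation}
Let $V^T_{\mathrm{reg}}$ be the locus where no $a_\beta$ vanishes. Let $Y\rs\subset Y$ be the dense open set of points $(gB,gv)$ for which the $V^T$-component of $v$ lies in $V^T_{\mathrm{reg}}$.

Lemma \ref{lem:rs} is the regular case of the Jordan decomposition; compare \cite[\S\S2 and 4]{ST26}.

\begin{lemma}\label{lem:rs}
The map $G/T\times V^T_{\mathrm{reg}}\to Y\rs$ given by $(gT,v)\mapsto(gB,gv)$ is bijective on $k$-points. Hence $W$ acts on $Y\rs(k)$ by $(gT,v)w=(gwT,w^{-1}v)$.
\end{lemma}

\begin{proof}
Let $v\in V_\emptyset$ have $V^T$-component $v_0\in V^T_{\mathrm{reg}}$. For a negative root $\beta$, applying $u_\beta(x)$ changes the $\beta$-component of $v$ by $\pm xa_\beta(v_0)v_\beta$, and otherwise changes only components of lower height. By induction on height, there is a unique $u\in U(k)$ with $v=uv_0$.
\end{proof}

\begin{remark}
The isogeny types in the definition of $V$ matter. In characteristic $2$, the set $Y\rs$ would be empty for $V=\mathfrak{sp}_{2n}$ and for $V=\mathfrak{so}_{2n+1}^*$. These are the two exceptional families of \cite[Theorem 1.1(iv)]{ST26}.
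\end{remark}

\section{Reduction to the exotic bundle}\label{sec:exotic}

In this section and the next we prove Theorem \ref{thm:main}\ref{van} for $P=B$. By the K\"unneth formula, we may assume in these two sections that $G$ is almost simple. Give $G$ its split $\mathbb F_p$-structure, with Frobenius endomorphism $F$.

Call $p$ \emph{special} if it is the ratio of the squared lengths of two roots. In that case $F$ factors as
\[
G\xrightarrow{\ \sigma\ }G'\xrightarrow{\ \sigma'\ }G,
\]
where $G'$ is simply connected of the dual type, and both isogenies are defined over $\mathbb F_p$ and respect the chosen tori and Borel subgroups. Each of them raises the coordinates on short-root groups to the $p$th power, and maps the long-root groups isomorphically onto the short-root groups of the target \cite[\S7.1]{CGP15}. If $p$ is not special, put $G'=G$, $\sigma=F$ and $\sigma'=\mathrm{id}$. Primes denote objects attached to $G'$.

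Put $K=\ker\sigma$ and $K'=\ker\sigma'$, and define
\[
\ff=\fk/(\fk\cap\fb),\quad \ff'=\fk'/(\fk'\cap\fb'),\qquad
\fe=\ff\oplus\sigma^*\ff',\quad \fe'=\ff'\oplus\sigma'^*\ff .
\]
The dimensions $m=\dim\ff$ and $m'=\dim\ff'$ add up to $N$. For $G=\mathrm{Sp}_{2n}$ and $p=2$, the bundle $G\times^B\fe^*$ is a form of Kato's exotic Springer resolution \cite{Kat09}.

The self-duality in the next proof is a version, for all types, of the one that Spice and Tsai construct on $\mathfrak{so}_{2n}\subset\mathfrak{sp}_{2n}$ in \cite[\S6]{ST26}.

\begin{lemma}\label{lem:exotic}
Each of the $B$-modules $\fg/\fb$ and $\fu^*$ has a filtration with associated graded module $\fe$.
\end{lemma}

\begin{proof}
We claim that the $G$-module $\fk$ has just one non-trivial composition factor $L$. If $p$ is special or $\Phi$ is simply laced, then the non-zero weights of $\fk$ form one $W$-orbit and have multiplicity one, so this is clear. Otherwise $\fk=\fg$. Let $L$ be the factor containing the long roots, and choose a long root $\beta$ and a short root $\alpha$ with $r=\langle\beta,\alpha^\vee\rangle\in\{2,3\}$. If $v\in L$ has weight $\beta$, then the root vectors satisfy $e_\alpha e_{-\alpha}v=rv$, and $r\ne p$. So the short root $\beta-\alpha$ is also a weight of $L$, which proves the claim. The weights of $L$ are stable under negation, so $L$ is self-dual.

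For a $G$-module $M$ with weights in $\Phi\cup\{0\}$, let $M^-$ be the sum of its weight spaces for negative roots, and put $M^+=M/(M^-+M^T)$. These are exact functors to $B$-modules that kill trivial modules. Hence
\[
(\fu\cap\fk)^*\cong(L^-)^*\cong(L^*)^+\cong L^+\cong\ff ,
\]
and similarly $(\fu'\cap\fk')^*\cong\ff'$. Finally, $d\sigma$ identifies $(\fg/\fb)/\ff$ with $\sigma^*\ff'$, and $\fu/(\fu\cap\fk)$ with $\sigma^*(\fu'\cap\fk')$.
\end{proof}

\section{Vanishing for Borel subgroups}\label{sec:borel}

Fix $i>0$. Put
\[
E=G\times^B\fe^*,\qquad C=\Sym(\fk\oplus\sigma^*\fk'),\qquad M(\lambda)=H^i(E,\cO(\lambda)).
\]
The surjection $\fk\oplus\sigma^*\fk'\to\fe$ gives a projective morphism $E\to\Spec C$, whose fibre over the origin is the zero section. Thus $M(\lambda)$ is a finitely generated graded $C$-module. Define $E'$, $C'$ and $M'(\lambda)$ in the same way for $G'$.

Choose $\mathbb F_p$-rational bases of $\fk$ and $\fk'$. They serve as variables for both $C$ and $C'$. Let $\phi\colon C'\to C$ be the $k$-algebra map that raises the variables from $\fk$ to the $p$th power and fixes the others. Let $\phi'\colon C\to C'$ do the same with $\fk'$ in place of $\fk$.

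For a proper monomial ideal $J$ of finite codimension, a finitely generated module $M$, and an integer $d\ge0$, put
\[
e_d(J,M)=\lim_{n\to\infty}d!\,n^{-d}\dim_kM/J^nM .
\]
This Hilbert--Samuel multiplicity is additive in short exact sequences, and depends only on the localisation of $M$ at the origin. It is zero, positive and finite, or infinite, according as that localisation has dimension less than, equal to, or greater than $d$.

Lemma \ref{lem:ineq} is our substitute for a Frobenius splitting. It rests on a variant of the description, in \cite{BMR08}, of differential operators twisted by $-\rho$.

\begin{lemma}\label{lem:ineq}
For every character $\lambda$ of $T'$, every $d$, and every $J\subset C'$ as above,
\[
p^{2m}\,e_d(J,M'(\lambda))\le e_d(\phi(J)C,M(\sigma^*\lambda)).
\]
The same holds with the primed and unprimed objects exchanged.
\end{lemma}

\begin{proof}
Let $f\colon\cB\to\cB'$ be induced by $\sigma$, and put $\cF=\ker(df)=\cL(\ff)$. On a translate of the big cell, $f$ raises $m$ of the root coordinates, say $x_1,\dots,x_m$, to the $p$th power, and preserves the others up to sign. There $\cF$ has basis $\partial_1,\dots,\partial_m$. Let $\cA_0$ be the algebra generated by $\cO_\cB$ and $\cF$ inside the sheaf of crystalline differential operators, i.e., those without divided powers. It is locally free over $\cO_\cB$ on the monomials in the $\partial_j$. Put $\cM=\cO((p-1)\rho)$ and
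\[
\cA=f_*(\cM\otimes\cA_0\otimes\cM^{-1}).
\]
The following facts are read off in these coordinates, as in \cite[\S\S1--2]{BMR08}.
\begin{enumerate}[label=(\alph*)]
\item The order filtration on $\cA$ has associated graded sheaf $f_*\Sym\cF$.
\item The $p$-linear map $\xi\mapsto\xi^p-\xi^{[p]}$ on $\cF$ embeds $\mathcal Z=\cL(\Sym\sigma'^*\ff)$ in the centre of $\cA$. Locally $\mathcal Z=\cO_{\cB'}[\partial_1^p,\dots,\partial_m^p]$, and $\cA$ is free of rank $p^{2m}$ over it.
\item The quotient of $\cA$ by the augmentation ideal of $\mathcal Z$ is $\mathcal End_{\cO_{\cB'}}(f_*\cM)$.
\end{enumerate}
By (b), $\widetilde\cA=\cA\otimes\cL(\Sym\ff')$ is a vector bundle of rank $p^{2m}$ on $E'$.

We claim that $\widetilde\cA$ is trivial over a neighbourhood of the origin in $\Spec C'$. The Steinberg module $\St=H^0(\cB,\cM)$ is simple for $G$, and projective for $\ker F$ \cite[II.10.2]{Jan03}. Since $K$ is normal in the smooth connected group $G$, the restriction of $\St$ to $K$ is a sum of copies of one simple module $L$. Then $L$ is projective for $K$, hence free for the unipotent group scheme $K\cap U$ of order $p^m$; so $\dim L\ge p^m$. Each fibre of $f_*\cM$ has dimension $p^m$ and receives a non-zero $K$-equivariant map from $\St$, so it is isomorphic to $L$.

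By Burnside's theorem, there are $p^{2m}$ elements of the enveloping algebra of $\fk$ that map to a basis of $\End L$. The action of $\fk$ on $\cM$ makes them global sections of $\widetilde\cA$. By (c), they form a basis at each point of the zero section. The locus where they do not form a basis thus has closed image in $\Spec C'$ that misses the origin. This proves the claim.

Put $H=H^i(E',\widetilde\cA\otimes\cO(\lambda))$. The claim gives
\[
e_d(J,H)=p^{2m}e_d(J,M'(\lambda)).
\]
On the other hand, by (a), the order filtration on $\widetilde\cA\otimes\cO(\lambda)$ has associated graded sheaf $f_*\cL(\Sym\fe\otimes k_{\sigma^*\lambda})$ on $\cB'$. Grade $C'$ by placing $\fk$ in degree $p$ and $\fk'$ in degree $0$. Since $\xi^p-\xi^{[p]}$ has symbol $\xi^p$, the ring $C'$ acts on the associated graded sheaf through $\phi$. Filter $H$ by the images of the cohomology of the terms of the order filtration. The long exact sequences show that $\gr H$ is a subquotient of the $C'$-module $M(\sigma^*\lambda)$. Since $J$ is homogeneous, $\gr(J^nH)$ contains $J^n\gr H$. Therefore
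\[
e_d(J,H)\le e_d(J,\gr H)\le e_d(\phi(J)C,M(\sigma^*\lambda)).
\]
The last assertion of the lemma follows by symmetry if $p$ is special, and is trivial otherwise.
\end{proof}

Let $\fm\subset C$ be the ideal of the origin. The ideal $\phi\phi'(\fm)C$ is generated by the $p$th powers of the variables, so it is a reduction of $\fm^p$, and multiplicities with respect to it are $p^d$ times those with respect to $\fm$. The two inequalities of Lemma \ref{lem:ineq} therefore combine to give
\begin{equation}\label{eq:growth}
e_d(\fm,M(p\lambda))\ge p^{2N-d}\,e_d(\fm,M(\lambda))\qquad(\lambda\in\Lambda,\ d\ge0).
\end{equation}

\begin{theorem}\label{thm:borel}
If $\lambda$ is dominant, then $\cO(\lambda)$ has no higher cohomology on $E$, on $T^*\cB$, on $G\times^B\fu$, or on $Y$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:exotic}, the statement for $E$ implies the statements for $T^*\cB$ and $G\times^B\fu$. These imply the statement for $Y$, because $V_\emptyset$ is an extension of a trivial module by $(\fg/\fb)^*$ or $\fu$.

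Suppose, then, that $M(\lambda)\ne0$. Since it is graded, \eqref{eq:growth} with $d=0$ shows that $M(p^r\lambda)\neq0$ for all $r$. Let $Q\supset B$ be the parabolic subgroup such that $\cO(\lambda)$ is ample on $G/Q$; we allow $Q=G$. Let $\psi\colon E\to G/Q\times\Spec C$ be the natural map, and put $\cG=R^i\psi_*\cO_E$. For large $n$, Serre vanishing and the Leray spectral sequence give
\[
M(n\lambda)=H^0(\cG\otimes\cO(n\lambda)).
\]
So the support $A$ of $\cG$ is non-empty. Since $i>0$, the fibres of $\psi$ over $A$ have positive dimension, and so $\dim A\le\dim E-1=2N-1$.

Let $d$ be the dimension of the image of $A$ in $\Spec C$. This image is a cone, and is the support of $M(n\lambda)$ for large $n$; so $e_d(\fm,M(n\lambda))$ is positive for large $n$. Over the generic point of a $d$-dimensional component of the cone, the fibre of $A$ has dimension at most $2N-1-d$. The length of $M(n\lambda)$ at that point is therefore $O(n^{2N-1-d})$. By the associativity formula for multiplicities,
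\[
e_d(\fm,M(n\lambda))=O(n^{2N-1-d}).
\]
For $n=p^r$ with $r\to\infty$, this contradicts \eqref{eq:growth}.
\end{proof}

\section{Reflection functors}\label{sec:refl}

From now on $G$ need not be almost simple, and all functors are derived. We write $\Hom^i$ for morphisms in the bounded derived category of $G$-equivariant coherent sheaves, and $\Ext^i$ for non-equivariant morphisms. Angle brackets denote the triangulated subcategory generated by a family of objects, \emph{without} adjoining direct summands. We write $\cF\equiv\cF'\bmod\cC$ if $\cF$ and $\cF'$ are joined by a zig-zag of morphisms whose cones lie in $\cC$. On $Y$, put
\[
\cD=\langle\cO(\lambda):\lambda\in\Lambda\rangle .
\]

If a $B$-module $M$ has $H^i(B,M)\neq0$, then some weight of $M$ is a sum of at least $i$ negative roots \cite[II.4.10]{Jan03}. Taking $M=\Sym V_\emptyset^*\otimes k_{\lambda-\mu}$, we find that
\begin{equation}\label{eq:hom}
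\begin{gathered}
\Hom^i(\cO(\mu),\cO(\lambda))=0\quad\text{unless}\\
\mu-\lambda\text{ is a sum of at least $i$ positive roots.}
\end{gathered}
\end{equation}

In this section we construct the affine braid group action of Riche and Bezrukavnikov--Riche \cite{Ric08,BR12}, for both choices of $V$. The method of checking the relations on line bundles is that of \cite{BR12}. By a \emph{kernel} we mean a bounded complex $\cK$ of equivariant coherent sheaves on $Y\times Y$ with cohomology supported on $Y\times_VY$. It defines the functor $p_{1*}(\cK\otimes p_2^*(\cdot))$, both equivariantly and non-equivariantly.

Let $s\in S$ be the reflection in the simple root $\alpha$, and fix $\omega\in\Lambda$ with $\langle\omega,\alpha^\vee\rangle=1$. Put $Y_s=G\times^{P_s}V_s$. The natural map $\pi\colon Y\to Y_s$ exhibits $Y$ as the zero scheme of a section of $\cO(\alpha)$ on the $\mathbb P^1$-bundle $G\times^BV_s\to Y_s$, whose relative canonical bundle is $\cO(-\alpha)$. Hence $\pi^!\cong\pi^*$, and the functor
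\[
R_s=\pi^*\pi_*
\]
is self-adjoint.

Let $\mathbb P\to Y$ be the pull-back of this $\mathbb P^1$-bundle along $\pi$. It has two maps to $\cB$, the first of them through $Y$, and so carries line bundles $\cO(\lambda,\mu)$. The fibre product $Y\times_{Y_s}Y$ is the zero scheme in $\mathbb P$ of a section of $\cO(0,\alpha)$. By \eqref{eq:root}, this section has the following properties.
\begin{itemize}
\item It vanishes on the whole fibre over $(gB,gv)$ exactly when $a_\alpha$ kills the $V^T$-component of $v$, and the $(-\alpha)$-component of $v$ is zero. This locus has codimension $2$ in $Y$. Let $Y^\circ$ be its complement.
\item Over $y\in Y\rs(k)$ it has two simple zeros, namely $(y,y)$ and $(y,ys)$.
\end{itemize}
In particular, the fibre product is a Cartier divisor in $\mathbb P$. It is thus Tor-independent, and its structure sheaf is the kernel of $R_s$. Write this divisor as $D+Z$, where $D$ is the diagonal. The normal bundle of $D$ is $\cO(\alpha)$, so
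\[
\cO(D)=\cO(\omega,\alpha-\omega)\quad\text{and}\quad\cO(Z)=\cO(-\omega,\omega).
\]
Let $T_s$ and $T_s'$ be the functors with kernels $\cO_Z$ and $\cO_Z(-D)$, and let $\theta_\lambda$ be tensor product with $\cO(\lambda)$. Then
\begin{equation}\label{eq:Tprime}
T'_s=\theta_{-\omega}T_s\theta_{\omega-\alpha}.
\end{equation}
Since $\cO_D(-Z)=\cO_D$, restricting $\cO_{D+Z}$ to $Z$ and to $D$ gives exact triangles
\begin{equation}\label{eq:triangles}
\mathrm{id}\to R_s\to T_s\qquad\text{and}\qquad T_s'\to R_s\to\mathrm{id}.
\end{equation}
The functors $R_s$, $T_s$ and $T_s'$ commute with tensor product with $\cL(M)$ for every $P_s$-module $M$.

\begin{lemma}\label{lem:line}
Let $\mu\in\Lambda$, and let $\cC$ be generated by the $\cO(\nu)$ with $\nu\in\mu+\Z\alpha$ strictly between $\mu$ and $s\mu$. Then $T_s\cO(\mu)$ and $T'_s\cO(\mu)$ lie in $\langle\cO(\mu),\cC,\cO(s\mu)\rangle$. If $\langle\mu,\alpha^\vee\rangle\le0$, then $T_s\cO(\mu)\equiv\cO(s\mu)\bmod\cC$. In particular, $T_s\cO(\mu)\cong\cO(s\mu)$ if $\langle\mu,\alpha^\vee\rangle$ is $0$ or $-1$.
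\end{lemma}

\begin{proof}
The resolution of $\cO_Z$ by $\cO(\omega,-\omega)\to\cO$ gives a triangle
\[
\cO(\omega)\otimes\cL(R\ind_B^{P_s}k_{\mu-\omega})\to\cL(R\ind_B^{P_s}k_\mu)\to T_s\cO(\mu).
\]
If $\langle\mu,\alpha^\vee\rangle\ge0$, then the first two terms lie in degree $0$, with weights $\mu,\dots,s\mu+\alpha$ and $\mu,\dots,s\mu$ respectively. Otherwise they lie in degree $1$, with weights $\mu+\alpha,\dots,s\mu$ and $\mu+\alpha,\dots,s\mu-\alpha$. (A list may be empty.) The statements about $T_s$ follow, and \eqref{eq:triangles} then gives the one about $T_s'$.
\end{proof}

Lemma \ref{lem:kernel} uses the density of $Y\rs$ to turn relations in $W$ into relations between functors.

\begin{lemma}\label{lem:kernel}
Let $\Psi$ be a composite of functors $T_s$ and $T'_s$ such that the corresponding product of reflections is $1\in W$. If $\Psi\cO(n\rho)\cong\cO(n\rho)$ for all $n\geq0$, then the kernel $\cK$ of $\Psi$ is the structure sheaf of the diagonal.
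\end{lemma}

\begin{proof}
The support of $\cK$ is projective over the first factor $Y$, and $p_2^*\cO(\rho)$ is relatively ample on it. By hypothesis, $p_{1*}(\cK\otimes p_2^*\cO(n\rho))$ is a line bundle for all $n\ge0$. By Serre vanishing, $\cK$ is therefore a sheaf, flat over $Y$ with Hilbert polynomial $1$. So it is a line bundle on the graph of a morphism $Y\to Y$. That morphism is the identity on $Y\rs(k)$, by Lemma \ref{lem:rs} and our description of $Z$, hence everywhere. The line bundle is $\Psi\cO\cong\cO$.
\end{proof}

\begin{proposition}\label{prop:braid}
The functor $T_s$ is invertible, with inverse $T'_s$, and the $T_s$ satisfy the braid relations. Moreover,
\[
T_s\theta_\lambda\cong\theta_\lambda T_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad
T_s\theta_{s\lambda}T_s\cong\theta_\lambda\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1.
\]
\end{proposition}

\begin{proof}
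Put $\Psi=T'_sT_s$. By Lemma \ref{lem:line} and \eqref{eq:Tprime}, $\Psi$ fixes $\cO$ and $\cO(-\rho)$. Over $Y^\circ$, the divisor $Z$ is the graph of a morphism $Y^\circ\to Y^\circ$, which is an involution because it is one on $Y\rs$. So $\Psi$ acts on $Y^\circ$ by tensor product with a line bundle, necessarily the trivial one. For $n\geq0$, the $\mathbb P^1$-bundle $\cB\to G/P_s$ carries an exact sequence
\[
0\to\cO(-\rho)\otimes\cL(M_1)\xrightarrow{\ \iota\ }\cL(M_0)\to\cO(n\rho)\to0
\]
with $P_s$-modules $M_0$ and $M_1$. Pull it back to $Y$. Then $\Psi(\iota)$ and $\iota$ are maps of vector bundles that are isomorphic on $Y^\circ$, hence on $Y$ by Hartogs' theorem. So $\Psi\cO(n\rho)\cong\cO(n\rho)$, and Lemma \ref{lem:kernel} gives $\Psi\cong\mathrm{id}$. By \eqref{eq:Tprime}, this says that $T_s\theta_{s\omega}T_s\cong\theta_\omega$. Everything except the braid relations follows.

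For these, fix $n\ge1$, and put $\cC=\langle\cO(\nu):|\nu|<|n\rho|\rangle$. By Lemma \ref{lem:line}, the $T_s^{\pm1}$ preserve $\cC$, and hence its right orthogonal $\cC^\perp$. By \eqref{eq:hom}, $\cO(n\rho)$ lies in $\cC^\perp$. If $w=s_r\cdots s_1$ is a reduced expression, then Lemma \ref{lem:line} also gives
\[
T_{s_r}^{-1}\cdots T_{s_1}^{-1}\cO(n\rho)\equiv\cO(nw\rho)\bmod\cC .
\]
Objects of $\cC^\perp$ that are congruent modulo $\cC$ are isomorphic, so the left side depends only on $w$. The same is true for $n=0$, since $T_s\cO\cong\cO$. Now apply Lemma \ref{lem:kernel}.
\end{proof}

\section{Positivity}\label{sec:pos}

Let $W_e=\Lambda\rtimes W$ act on $\Lambda\otimes\mathbb R$, and write $t_\lambda$ for translation by $\lambda$. The length of $x\in W_e$ is the number of hyperplanes $\langle\cdot,\beta^\vee\rangle=n$, with $n\in\Z$, that separate the fundamental dominant alcove from its image under $x$. Let $S_a\supset S$ be the set of simple affine reflections, and $\Omega$ the group of elements of length $0$.

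The braid group of $W_e$ has generators $T_x$, with $T_xT_y=T_{xy}$ when lengths add. It also has the Bernstein presentation \cite[\S3.3]{Mac03}. The generators there are the $T_s$ for $s\in S$ and a copy $\{\theta_\lambda\}$ of $\Lambda$, with $\theta_\lambda=T_{t_\lambda}$ for dominant $\lambda$, and the relations are those of Proposition \ref{prop:braid}. We thus obtain an invertible functor $T_x$ for every $x\in W_e$.

If $s\in S_a\setminus S$, then $T_s=bT_{s'}b^{-1}$ for some $s'\in S$ and some $b$ in the braid group. Indeed, if $s$ is joined to some $s'$ by a simple edge of the Coxeter diagram, we may take $b=T_{s'}T_s$. Otherwise its component has type $\widetilde{\mathsf A}_1$ or $\widetilde{\mathsf C}_n$, and an element of $\Omega$ exchanges the two ends. Following \cite{BM13}, put $R_s=bR_{s'}b^{-1}$. Then, for every $s\in S_a$, the functor $R_s$ is self-adjoint and fits into the triangles \eqref{eq:triangles}, with $T_s'=T_s^{-1}$.

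Since $T_s\cO\cong\cO$ for $s\in S$, the objects
\[
\nabla_\lambda=T_x\cO\quad\text{and}\quad\Delta_\lambda=(T_{x^{-1}})^{-1}\cO
\]
depend only on $\lambda=x(0)$. If $\lambda$ is dominant, then $\nabla_\lambda=\cO(\lambda)$. A \emph{Bott--Samelson object} is one of the form $R_{s_1}\cdots R_{s_n}T_\tau\cO$, with $s_j\in S_a$ and $\tau\in\Omega$. All these objects lie in $\cD$.

Let $\cU$ be the smallest class of objects that contains every $\nabla_\lambda$ and is closed under extensions and the shift $[1]$. Lemma \ref{lem:U} is where Theorem \ref{thm:borel} enters the proof for general $P$.

\begin{lemma}\label{lem:U}\hfill
\begin{enumerate}[label=(\roman*)]
\item For $s\in S_a$, the object $R_s\nabla_\mu$ is an extension of $\nabla_\mu$ and $\nabla_{s\mu}$, in some order; and similarly for $\Delta$. So a Bott--Samelson object is an iterated extension of objects $\nabla_\mu$, and also of objects $\Delta_\mu$.
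\item The class $\cU$ is stable under $R_s$ and $T_s^{-1}[1]$ for $s\in S_a$, and under $T_x$ for $x\in W_e$.
\item If $\cS$ is a Bott--Samelson object or some $\Delta_\lambda$, and $\cF\in\cU$, then $\Hom^i(\cS,\cF)$ and $\Ext^i(\cS,\cF)$ vanish for $i>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nabla_{s\mu}=T_s^{\pm1}\nabla_\mu$ and $\Delta_{s\mu}=T_s^{\mp1}\Delta_\mu$ for a suitable sign, and $T_\tau$ permutes the $\nabla_\mu$ and the $\Delta_\mu$ for $\tau\in\Omega$. So (i) follows from \eqref{eq:triangles}, and (ii) follows from (i) and \eqref{eq:triangles}.

By (ii) and adjunction, it suffices to prove (iii) for $\cS=\cO$ and $\cF=\nabla_\mu$. The equivalences $T_s$ with $s\in S$ fix $\cO$, so we may replace $\mu$ by its dominant conjugate. Now use \eqref{eq:hom} for $\Hom^i$, and Theorem \ref{thm:borel} for $\Ext^i$.
\end{proof}

The same reduction to dominant weights shows that
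\begin{equation}\label{eq:O}
\Hom^\bullet(\cO,\nabla_\mu)=0=\Hom^\bullet(\Delta_\mu,\cO)\qquad(\mu\ne0).
\end{equation}

Let $x_\lambda$ be the shortest element of $t_\lambda W$. Write $\mu\preceq\lambda$ if $x_\mu\le x_\lambda$ in the Bruhat order. Passage to shortest coset representatives preserves the Bruhat order \cite[Proposition 2.5.1]{BB05}, so $y\le x$ implies $y(0)\preceq x(0)$. Call $\Sigma\subset\Lambda$ a \emph{lower set} if $\mu\preceq\lambda\in\Sigma$ implies $\mu\in\Sigma$, and then put $\cD_\Sigma=\langle\nabla_\mu:\mu\in\Sigma\rangle$.

\begin{lemma}\label{lem:order}\hfill
\begin{enumerate}[label=(\roman*)]
\item Modulo $\langle\nabla_\mu:\mu\prec\lambda\rangle$, the object $\nabla_\lambda$ is congruent to $\Delta_\lambda$, to $\cO(\lambda)$, and to a Bott--Samelson object. Hence $\cD_\Sigma$ is also generated by the $\Delta_\mu$, and by the $\cO(\mu)$, with $\mu\in\Sigma$; and $\cD$ is generated by the Bott--Samelson objects.
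\item If $\lambda\neq\mu$, then $\Hom^\bullet(\Delta_\lambda,\nabla_\mu)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:U}(i) and \eqref{eq:triangles}, each of $T_s$, $T_s^{-1}$ and $R_s$ sends $\nabla_\mu$ into $\langle\nabla_\mu,\nabla_{s\mu}\rangle$; and similarly for $\Delta$.

Take a reduced expression $x_\lambda=s_1\cdots s_n\tau$, and consider the objects $F_1\cdots F_nT_\tau\cO$ with $F_j\in\{T_{s_j},T_{s_j}^{-1},R_{s_j}\}$. If one $F_j$ is omitted, the result lies in $\langle\nabla_{y(0)}:y<x_\lambda\rangle$. By \eqref{eq:triangles}, all our objects are therefore congruent modulo $\langle\nabla_\mu:\mu\prec\lambda\rangle$. They include $\nabla_\lambda$, $\Delta_\lambda$, and a Bott--Samelson object.

They also include $\cO(\lambda)$. To see this, choose $\nu$ with $\nu$ and $\nu+\lambda$ dominant, so that $\theta_\lambda=T_{t_\nu}^{-1}T_{t_\nu t_\lambda}$. Write $t_\lambda=s_1\cdots s_n\tau w$ with $w\in W$, and use $T_{ys}=T_yT_s^{\pm1}$ repeatedly. We find that $\theta_\lambda$ is $T_{s_1}^{\pm1}\cdots T_{s_n}^{\pm1}T_\tau$ times a word in the $T_s^{\pm1}$ with $s\in S$, and that word fixes $\cO$. The rest of (i) follows by induction on length.

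For (ii), suppose that $\Hom^\bullet(\Delta_\lambda,\nabla_\mu)=\Hom^\bullet(\cO,T_{x_\lambda^{-1}}\nabla_\mu)$ is non-zero. The object $T_{x_\lambda^{-1}}\nabla_\mu$ lies in $\langle\nabla_{y^{-1}\mu}:y\le x_\lambda\rangle$, so \eqref{eq:O} gives $\mu\preceq\lambda$. Writing the same space as $\Hom^\bullet(T_{x_\mu}^{-1}\Delta_\lambda,\cO)$ gives $\lambda\preceq\mu$.
\end{proof}

The next lemma is a standard fact about silting subcategories \cite{AI12}. It allows us to deduce non-equivariant vanishing from equivariant vanishing.

\begin{lemma}\label{lem:silting}
Let $\cF\in\cD$. If $\Hom^i(\cS,\cF)=0$ for all $i>0$ and all Bott--Samelson objects $\cS$, then $\cF$ is a direct summand of an object of $\cU$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:order}(i), $\cF$ is an iterated extension of shifted Bott--Samelson objects. By Lemma \ref{lem:U}, a triangle $\cS[a]\to\cG\to\cS'[b]$ with $a\geq b$ splits. We may therefore reorder the factors to get a triangle $\cF'\to\cF\to\cF''$, in which $\cF'$ is built from negative shifts and $\cF''$ from non-negative ones. The first map is zero by hypothesis, and $\cF''$ lies in $\cU$.
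\end{proof}

\section{Passage to a parabolic subgroup}\label{sec:par}

Write $P=P_I$ and $d=\dim P/B$, and let $2\rho_I$ be the sum of $\Phi_I^+$. Consider
\[
Y\xleftarrow{\ j\ }G\times^B\fn\xrightarrow{\ q\ }X,\qquad
\Pi\cF=q_*\bigl(j^*\cF\otimes\cO(-\rho)\bigr).
\]
This is a variant of a functor studied by Achar, Cooney and Riche \cite{AR18,ACR18}, whose work is the model for this section.

The relative canonical bundle of $q$ and the determinant of the normal bundle of $j$ are both $\cO(-2\rho_I)$. Hence $\Pi$ has the right adjoint
\[
\Pi^!\cG=j_*\bigl(q^*\cG\otimes\cO(\rho-2\rho_I)\bigr)[d],
\]
and a shift of $\Pi^!$ is left adjoint to $\Pi$. Put $\Theta=\Pi^!\Pi$.

If $s\in I$, then $j^*R_s\cF$ is a pull-back along the $\mathbb P^1$-bundle $G\times^B\fn\to G\times^{P_s}\fn$, on whose fibres $\cO(-\rho)$ has degree $-1$. So $\Pi R_s=0$, and \eqref{eq:triangles} gives $\Pi T_s\cF\cong\Pi\cF[1]$.

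Call $\mu$ \emph{$I$-dominant} if it pairs non-negatively with the simple coroots of $\Phi_I$, and write $\mu^+$ for the $I$-dominant element of $W_I\mu$. If $s=s_\alpha\in I$ and $\langle\mu,\alpha^\vee\rangle>0$, then $sx_\mu>x_\mu$, so that $\nabla_{s\mu}=T_s\nabla_\mu$ and $\Delta_{s\mu}=T_s^{-1}\Delta_\mu$. Hence, for every $\mu$, there is some $a\ge0$ with
\begin{equation}\label{eq:shift}
\Pi\nabla_\mu\cong\Pi\nabla_{\mu^+}[a]\quad\text{and}\quad\Pi\Delta_\mu\cong\Pi\Delta_{\mu^+}[-a].
\end{equation}
The element $x_{\mu^+}$ is the shortest in $W_It_\mu W$. Thus $\mu^+\preceq\mu$, and $\mu\mapsto\mu^+$ preserves $\preceq$. For $I$-dominant $\lambda$, the sets
\[
\Sigma_\lambda=\{\mu:\mu^+\preceq\lambda\}\quad\text{and}\quad\Sigma'_\lambda=\Sigma_\lambda\setminus W_I\lambda
\]
are therefore $W_I$-stable lower sets.

\begin{lemma}\label{lem:theta}
Let $\Sigma$ be a $W_I$-stable lower set.
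\begin{enumerate}[label=(\roman*)]
\item If $\mu\in\Sigma$ and $\beta\in\Phi_I$, then $\Sigma$ contains the $\beta$-string from $\mu$ to $s_\beta\mu$.
\item If $\lambda\in\Sigma$ is $I$-dominant, then $\Theta\cO(\lambda)$ is an iterated extension of objects $\cO(\nu)[n]$ with $\nu\in\Sigma$ and $n\ge d$.
\item The functor $\Theta$ preserves $\cD_\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), we may assume that $\beta$ and $n=\langle\mu,\beta^\vee\rangle$ are positive. For $0<c<n$, the hyperplane $\langle\cdot,\beta^\vee\rangle=n-c$ separates the fundamental alcove from its image under $x_\mu$. The reflection $r$ in this hyperplane thus satisfies $rx_\mu<x_\mu$, and so $\mu-c\beta=r\mu\preceq\mu$.

For (ii), Kempf's vanishing theorem and \cite[II.5.4]{Jan03} show that $R\ind_B^Pk_{\lambda-\rho}$ is a $P$-module $M$ in degree $0$, possibly zero. By the Koszul resolution of $j_*\cO$, the object $\Theta\cO(\lambda)$ is an iterated extension of objects $\cO(\nu)[n]$, with $n\geq d$ and $\nu$ a weight of
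\[
M\otimes k_{\rho-2\rho_I}\otimes{\textstyle\bigwedge^\bullet}(V_\emptyset/\fn)^*.
\]
The weights of the product of the last two factors are the $\rho-\sum_{\beta\in A}\beta$ with $A\subset\Phi_I^+$, and these form a $W_I$-stable set. So every $W_I$-conjugate of $\nu$ is $\lambda$ minus a sum of roots in $\Phi_I^+$. By (i) and \cite[\S13.4, Lemma B]{Hum72}, $\nu$ lies in $\Sigma$.

For (iii), we show that $\Theta\nabla_\mu\in\cD_\Sigma$ for $\mu\in\Sigma$, by induction on the length of $x_\mu$. By \eqref{eq:shift}, we may assume that $\mu$ is $I$-dominant. By Lemma \ref{lem:order}(i) and the inductive hypothesis, we may then replace $\nabla_\mu$ by $\cO(\mu)$, and apply (ii).
\end{proof}

\begin{proposition}\label{prop:theta}
If $\cF\in\cU$, then $\Theta\cF$ is a direct summand of an object of $\cU$.
\end{proposition}

\begin{proof}
The object $\Theta\cF$ lies in $\cD$, by Lemma \ref{lem:theta}(iii). By Lemmas \ref{lem:silting} and \ref{lem:U}(i), it suffices to show that
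\[
\Hom^i(\Delta_\lambda,\Theta\nabla_\mu)=\Hom^i(\Pi\Delta_\lambda,\Pi\nabla_\mu)
\]
vanishes for all $\lambda$ and $\mu$ and all $i>0$. By \eqref{eq:shift}, we may assume that $\lambda$ and $\mu$ are $I$-dominant.

If $\lambda\not\preceq\mu$, then $\lambda\notin\Sigma_\mu$, while $\Theta\nabla_\mu\in\cD_{\Sigma_\mu}$. So our space vanishes in all degrees, by Lemma \ref{lem:order}(ii). If $\mu\not\preceq\lambda$, then, in the same way, $\Hom^\bullet(\Theta\Delta_\lambda,\nabla_\mu)$ vanishes. This is a shift of our space, by the left adjunction.

It remains to treat $\lambda=\mu$. Put $\cC=\cD_{\Sigma'_\lambda}$. This category is preserved by $\Theta$, and by $T_s^{\pm1}$ for $s\in I$, and it is killed by $\Hom^\bullet(\Delta_\lambda,\cdot)$. We have $\nabla_\lambda\equiv\cO(\lambda)\bmod\cC$, so we may replace $\Theta\nabla_\lambda$ by $\Theta\cO(\lambda)$. By Lemma \ref{lem:theta}(ii), it is now enough to show that
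\[
\Hom^i(\Delta_\lambda,\cO(\nu))=0\qquad(\nu\in W_I\lambda,\ i>d).
\]
Write $\nu=s_r\cdots s_1\lambda$, with $r\le d$ and $s_1,\dots,s_r\in I$, in such a way that each reflection is applied to a weight that is positive on the corresponding simple coroot. The weights in the interiors of the resulting strings lie in $\Sigma_\lambda$, by Lemma \ref{lem:theta}(i). They are shorter than $\lambda$, so they lie in $\Sigma_\lambda'$. Lemma \ref{lem:line} thus gives
\[
\cO(\nu)\equiv T_{s_r}^{-1}\cdots T_{s_1}^{-1}\nabla_\lambda\bmod\cC.
\]
The right side lies in $\cU[-r]$ by Lemma \ref{lem:U}(ii), and we conclude by Lemma \ref{lem:U}(iii).
\end{proof}

\section{Vanishing for parabolic subgroups}\label{sec:end}

Let $\lambda$ be a dominant character of $P$, and let $\cS$ and $\cS'$ be Bott--Samelson objects. Then $\theta_\lambda\cS'=T_{t_\lambda}\cS'$ lies in $\cU$. The projection formula, Proposition \ref{prop:theta}, and Lemma \ref{lem:U}(iii) give
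\begin{equation}\label{eq:ext}
\Ext^i(\Pi\cS,\Pi\cS'\otimes\cO(\lambda))=\Ext^i(\cS,\Theta\theta_\lambda\cS')=0\qquad(i>0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The complex $\Pi\cO(\rho)=\cO_X$ has rank $1$. Rank is additive in triangles, and $\cO(\rho)$ is an iterated extension of shifted Bott--Samelson objects. So there is a Bott--Samelson object $\cS$ such that the rank of the perfect complex $\Pi\cS$ is prime to $p$. The composite of the unit and the trace,
\[
\cO_X\to(\Pi\cS)^\vee\otimes\Pi\cS\to\cO_X,
\]
is multiplication by this rank, hence invertible. Therefore $H^i(X,\cO(\lambda))$ is a direct summand of $\Ext^i(\Pi\cS,\Pi\cS\otimes\cO(\lambda))$, and \eqref{eq:ext} proves \ref{van}.

By \ref{van}, the character of each graded piece of $k[X]$ is an Euler characteristic, so it is the same as in characteristic $0$. There the moment map is generically finite onto its image. Comparing Hilbert series, we see that $k[X]$ has Krull dimension $\dim X$. The projective morphism $f\colon X\to\Spec k[X]$ satisfies $Rf_*\cO_X=\cO$, so it is birational. The canonical bundle of $X$ is trivial, because $\fn$ has the same weights as $(\fg/\fp)^*$. By Grothendieck duality, the dualising complex of $\Spec k[X]$ is $Rf_*\omega_X[\dim X]\cong\cO[\dim X]$. This proves \ref{rat}.

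For \ref{tilt}, choose $\lambda$ so that $\cO(\lambda)$ is very ample on $G/P$. Since $X$ is affine over $G/P$, finitely many of the bundles $\cO(n\lambda)=\Pi\cO(\rho+n\lambda)$ generate its derived category. Hence so does a finite direct sum $\cE$ of complexes $\Pi\cS$. By \eqref{eq:ext} for the multiples of $\lambda$, and Serre vanishing, $\cE^\vee\otimes\cE$ has no cohomology sheaves in positive degrees. The derived fibre of $\cE$ at each point therefore lies in a single degree. Since $X$ is connected, $\cE$ is a shift of a vector bundle, and this bundle is tilting by \eqref{eq:ext}.

Finally, suppose that $p$ is good, so that $\fg/\fb\cong\fu^*$. By \cite{KLT99}, each graded piece of $H^0(T^*\cB,\cO(\mu))$ has a good filtration for dominant $\mu$. By Theorem \ref{thm:borel}, the same follows for $H^0(Y,\cO(\mu))$. Thus $\Hom^i(M\otimes\cO,\cO(\mu))=0$ for every Weyl module $M$ and every $i>0$. All our functors commute with tensor product with $M$, so Lemma \ref{lem:U}(iii) and \eqref{eq:ext} remain true with $\Hom^i(M\otimes\cdot\,,\cdot)$ in place of $\Ext^i(\cdot,\cdot)$. The unit and the trace are equivariant, so the proof of \ref{van} now gives $\Ext^1_G(M,H^0(X,\cO(\lambda)))=0$. Part \ref{good} follows from Donkin's criterion \cite[II.4.16]{Jan03}.
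\end{proof}

Remark \ref{rem:Z} records two immediate consequences of Theorem \ref{thm:main}\ref{van}.

\begin{remark}\label{rem:Z}
Over $\Z$, each group $R^i\ind_P^G(\Sym^n\fn^*\otimes\Z_\lambda)$ is finitely generated, and its reduction modulo $p$ embeds in the corresponding group over $\mathbb F_p$. It therefore vanishes when $i>0$ and $\lambda$ is a dominant character of $P$.

A sheaf of twisted crystalline differential operators on $G/P$ is filtered by the symmetric powers of the tangent bundle. So it has no higher cohomology, whatever the twist and the characteristic.
\end{remark}

\end{document}
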